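# Efficient quantum Fourier transforms over the finite linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct quantum circuits of size $\mathrm{poly}(n,\log q,\log(1/\varepsilon))$ for the Fourier transforms over $\mathrm{GL}_n(\mathbb F_q)$, $\mathrm{SL}_n(\mathbb F_q)$, $\mathrm{PGL}_n(\mathbb F_q)$ and $\mathrm{PSL}_n(\mathbb F_q)$. The best previous bound in general rank was $q^{O(n)}$.

## 1. Introduction

Choose an orthonormal basis in each irreducible representation $\pi$ of a finite group $G$. The quantum Fourier transform (QFT) is the unitary

$$|g\rangle\longmapsto\sum_{\pi,i,j}\sqrt{\frac{\dim\pi}{|G|}}\;\pi(g)_{ij}\,|\pi,i,j\rangle .$$

One asks for circuits of size polynomial in $\log|G|$.

**Previous results.** Beals [1] found such circuits for the symmetric groups. For the four families of linear groups, Moore, Rockmore and Russell [12] obtained size $q^{O(n)}$. Childs and van Dam [5] list $\mathrm{GL}_n(\mathbb F_q)$ among the important groups with no known efficient QFT. In August 2026, Bruinsma, Posta, Stokvis, Grinko and Ozols [4] obtained size $\mathrm{poly}(\log q,\log(1/\varepsilon))$ for $\mathrm{GL}_2(\mathbb F_q)$. Their survey still records $q^{O(n)}$ as the best bound in general rank.

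**Theorem.** *Let $G$ be $\mathrm{GL}_n(\mathbb F_q)$, $\mathrm{SL}_n(\mathbb F_q)$, $\mathrm{PGL}_n(\mathbb F_q)$ or $\mathrm{PSL}_n(\mathbb F_q)$. For every $n$, every prime power $q$ and every $\varepsilon>0$, a circuit of size $\mathrm{poly}(n,\log q,\log(1/\varepsilon))$ implements the QFT over $G$ to operator-norm error $\varepsilon$.*

Representations and basis vectors are labelled by explicit strings of polynomial length. The circuit is constructed in classical polynomial time from models, primitive elements and embeddings of the fields $\mathbb F_{q^r}$, $r=O(n\log n)$. These data can be found in quantum polynomial time.

To my knowledge, the theorem is new for every fixed $q$, including $q=2$, and for every fixed $n\ge3$. It is an asymptotic result: the exponents and constants are large, and I have not optimized them.

**Method.** Like Halverson and Thiem [9], we work with Harish-Chandra restriction and induction. They iterate these functors, using explicit idempotents and coset representatives. The exponentially large index is then carried by free vectors over $\mathbb F_q$, and the branching is that of the symmetric group. They use this to find a basis of the module that defines the $q$-partition algebra. We restrict the regular representation one rank at a time and make each step a circuit.

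To do so we keep the nontrivial characters of the unipotent radicals as well, as in the Gelfand–Zelevinsky theory of derivatives [14]. This leaves Whittaker vectors of generic representations (§3). We read their labels (§4) and move them into a Hecke algebra (§6), where an insertion algorithm finishes the transform (§§5, 7).

## 2. Preliminaries

Give $\mathbb C[G]$ the involution $g^*=g^{-1}$, the trace $\operatorname{tr}(g)=\delta_{g,1}$, and the inner product $\operatorname{tr}(a^*b)$. Write $\hat a=a/\|a\|$, and let $z_\pi$ be the central idempotent of $\pi$. A QFT is the same as a map $\hat E^\pi_{ij}\mapsto|\pi,i,j\rangle$, where the $E^\pi_{ij}=(E^\pi_{ji})^*$ form a complete system of matrix units.

### Circuits

An isometry $V$ is *efficient* if a circuit of size $\mathrm{poly}(n,\log q,\log(1/\varepsilon))$ takes $\xi\otimes|0\rangle$ to within $\varepsilon\|\xi\|$ of $V\xi\otimes|0\rangle$ for every $\xi$ in its domain. Thus phases count and no garbage remains. Circuits may be controlled on labels. A subspace is *testable* if the coherent measurement of its projection is efficient. We use three standard facts.

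**(Q1)** The following are efficient: Fourier transforms over products of cyclic groups; isometries of polynomial dimension with efficiently computable entries; and injections of bit strings that can be computed and inverted in quantum polynomial time. In particular, we may use polynomial factorization and discrete logarithms.

**(Q2)** Let $H=\bigoplus H_\sigma$. Suppose that an algorithm outputs $\sigma$ on every state in $H_\sigma$, with error $\delta$ and cost $\mathrm{poly}(n,\log q,\log(1/\delta))$. Then $\xi\mapsto|\sigma\rangle\otimes\xi$ $(\xi\in H_\sigma)$ is efficient. Indeed, take $\delta$ exponentially small, run the algorithm coherently, copy the answer and reverse the computation.

**(Q3)** Let $T$ be a product of boundedly many factors, each an efficient isometry with testable domain, the adjoint of one, or a testable projection. If its nonzero singular values are at least $1/\mathrm{poly}(n,\log q)$, then the partial isometry in its polar decomposition is efficient on its initial space. This is amplitude amplification in the form of singular vector transformation [7].

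For example, (Q3) prepares the uniform superposition over $G_k=\mathrm{GL}_k(\mathbb F_q)$, since more than a quarter of all matrices are invertible.

Below, $H$ denotes a space $\mathbb C[G_K]$ on which $G_k$ acts on the left through a diagonal block. Each left-hand circuit has a right-hand version, obtained by conjugating with $\xi\mapsto\xi^*$. To implement it, invert group elements before and after the circuit and complex-conjugate every gate.

### Representations

For a composition $\alpha$ of $k$, let $L_\alpha U_\alpha$ be the block upper triangular subgroup, and let $u_\alpha$ be the average over its unipotent radical $U_\alpha$. For $a_i\in\mathbb C[G_{\alpha_i}]$ put

$$a_1\circ\cdots\circ a_\ell=u_\alpha\,(a_1\otimes\cdots\otimes a_\ell).$$

This operation is associative and defines a nonunital $*$-homomorphism $\mathbb C[L_\alpha]\to\mathbb C[G_k]$. Write $\times$ for Harish-Chandra induction. The ratio $\dim\pi/\prod_{i\le k}(q^i-1)$ is multiplicative under $\times$.

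Fix a nontrivial additive character $\psi$ of $\mathbb F_q$. Let $f_k$ be the idempotent of the character $u\mapsto\psi(\sum_i u_{i,i+1})$ of the unitriangular group. Put

$$f_\alpha=f_{\alpha_1}\circ\cdots\circ f_{\alpha_\ell},\qquad N_k=\prod_{i=1}^{k-1}(q^i-1).$$

An irreducible $\pi$ is *generic* if $f_k\pi\neq0$. We use the following classical facts; see [8], [11, Ch. IV] and [14, Ch. III], and also [13] for (R4).

**(R1)** The cuspidal representations $\rho$ of $G_d$ correspond to the Frobenius orbits of size $d$ of characters $\theta$ of $\mathbb F_{q^d}^\times$. We write $\theta\in\rho$ and $d_\rho=d$. The dimension of $\rho$ is $N_d$, and its central character is $\theta|_{\mathbb F_q^\times}$.

**(R2)** Each irreducible occurs in a product $\rho_1\times\cdots\times\rho_m$ of cuspidals. The multiset $\sigma=\sum m_\rho\rho$ of factors is unique. We call it the *support*, and its *degree* is $\sum m_\rho d_\rho$. The dimension of the Hom space between two such products is the number of permutations carrying one sequence of factors to the other.

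**(R3)** Each support $\sigma$ of degree $k$ belongs to exactly one generic irreducible $\tau_\sigma$. It occurs once in the product of the cuspidals, $\dim f_k\tau_\sigma=1$, and

$$\dim\tau_\sigma=\frac{q^{-k}\prod_{i=1}^k(q^i-1)}{\prod_\rho\prod_{i=1}^{m_\rho}(1-q^{-id_\rho})},\qquad
u_{(r,k-r)}\tau_\sigma\cong\bigoplus_{\substack{\sigma'+\sigma''=\sigma\\ \deg\sigma'=r}}\tau_{\sigma'}\otimes\tau_{\sigma''}.$$

**(R4)** Let $\chi_\sigma$ be the character of $\tau_\sigma$, where $\deg\sigma=r$. Let $\gamma\in\mathbb F_{q^r}^\times\subset G_r$ have degree $r$ over $\mathbb F_q$. Then $\chi_\sigma(\gamma)=0$ unless $\sigma$ is a multiple of one cuspidal $\rho$. In that case

$$\chi_\sigma(\gamma)=(-1)^{r-1}\sum_{\theta\in\rho}\theta(\operatorname{Nm}\gamma),$$

where $\operatorname{Nm}$ is the norm to $\mathbb F_{q^{d_\rho}}$.

Put $z_\sigma=z_{\tau_\sigma}$ and $J_\sigma=f_kz_\sigma$. The $J_\sigma$ are minimal projections with sum $f_k$. There are at most $q^d/d$ cuspidals of degree $d$, so (R3) gives

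$$\beta_\sigma:=\frac{N_k}{\dim\tau_\sigma}\ \ge\ \exp\Big(-4\sum_{\rho:\,m_\rho>0}q^{-d_\rho}\Big)\ \ge\ (ek)^{-4}.\tag{1}$$

## 3. Iterated restriction

Let $X_\alpha$ be the set of sequences $x=(x_1,\dots,x_{k-1})$ of row vectors $x_i\in\mathbb F_q^i$ such that $x_i=0$ exactly when $i$ is a partial sum of $\alpha$. In particular, $|X_{(k)}|=N_k$. By a fixed rule choose $h(x_i)\in G_i$ with last row $x_i$, taking $h(0)=1$. Embed $G_i$ in the upper left corner, and put $g_x=h(x_1)\cdots h(x_{k-1})$.

**Lemma 1.** *The map*

$$\xi\longmapsto\sum_\alpha\sum_{x\in X_\alpha}|x\rangle\otimes f_\alpha g_x\xi$$

*is an efficient unitary from $H$ onto $\bigoplus_\alpha\mathbb C^{X_\alpha}\otimes f_\alpha H$.*

*Proof.* Let $C_i\cong\mathbb F_q^i$ be the group of unitriangular matrices whose off-diagonal entries lie in column $i+1$. Its characters are $c\mapsto\psi(x_ic)$. Call such a character standard if $x_i$ is $0$ or $(0,\dots,0,1)$.

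For $i=k-1,\dots,1$, coherently measure the character $x_i$ of $C_i$, and then apply $h(x_i)$. The measurement uses the controlled action of $C_i$ and an abelian Fourier transform. The element $h(x_i)$ carries the $x_i$-eigenspace unitarily onto a standard eigenspace.

For $j>i$, both $C_i$ and $G_i$ normalize $C_j$ and fix its standard characters. Each step therefore preserves the earlier conditions and is unitary onto the sum of the new joint eigenspaces. The final joint eigenspaces are the spaces $f_\alpha H$. ∎

In particular, each $f_\alpha H$ is testable. We also obtain an efficient isometry on $f_k\mathbb C[G_k]f_k$:

$$Wa=N_k^{-1/2}\sum_{x\in X_{(k)}}g_x^{-1}ag_x .$$

To implement it, prepare a uniform $x$, multiply by $g_x$ on the right, and invert Lemma 1 on the left. By Lemma 1, $\sum_xg_x^{-1}J_\sigma g_x$ is a projection of rank $N_k$ in the block of $\tau_\sigma$. Hence

$$\langle\hat z_\sigma,W\hat J_\sigma\rangle=\sqrt{\beta_\sigma}.\tag{2}$$

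## 4. Reading the label of a generic representation

Consider the efficient isometry

$$\Delta:H\to\mathbb C[G_k]\otimes H,\qquad\Delta\xi=|G_k|^{-1/2}\sum_gg\otimes g^{-1}\xi .$$

If $\xi\in z_\sigma H$, then $\Delta\xi\in z_\sigma\mathbb C[G_k]\otimes z_\sigma H$. Repeating $\Delta$ thus gives any number of registers supported in $z_\sigma\mathbb C[G_k]$, without knowledge of $\sigma$. We call these *samples*. A related copying of representation labels appears in [3].

**Lemma 2.** *Without knowing $\sigma$, one can convert a sample to $\hat J_\sigma$ with probability $\beta_\sigma^2$, and convert $\hat J_\sigma$ to $\hat z_\sigma$ with probability $\beta_\sigma$. In both cases success is flagged.*

*Proof.* Multiply on both sides by independent uniform group elements. This gives the maximally mixed state on the block, independent of all other registers. Apply Lemma 1 on both sides. Both compositions equal $(k)$ with probability $\beta_\sigma^2$, and the remaining register is then $\hat J_\sigma$.

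For the second conversion, apply $W$, conjugate by a uniform superposition of group elements, and test whether that superposition is still uniform. Success projects onto the centre of the group algebra. Now use (2). ∎

Define a set of characters of $\mathbb F_{q^r}^\times$ by

$$\Theta_r(\sigma)=\{\theta\circ\operatorname{Nm}:\ \theta\in\rho,\ \ d_\rho\mid r,\ \ r/d_\rho\le m_\rho\}.$$

It has at most $k=\deg\sigma$ elements, and distinct pairs $(\rho,\theta)$ give distinct elements.

**Lemma 3.** *Suppose $r\le k$ and $q^r\ge10^4k^6$. Then $\Theta_r(\sigma)$ can be found in polynomial time, with error $\delta$, from $O(k^2\log(k/\delta))$ copies of $\hat z_\sigma$.*

*Proof.* Let $F=\mathbb F_{q^r}$. Let $\Omega$ be the set of pairs $(\gamma,g')\in F^\times\times G_{k-r}$ such that $\gamma$ has degree $r$ and is not an eigenvalue of $g'$.

Start with $\hat z_\sigma=|G_k|^{-1/2}\sum_g\overline{\chi_\sigma(g)}\,g$. Append a uniform index $i\in\{1,\dots,k\}$. Replace $i$ by the $i$th simple eigenvalue $\gamma\in F$ of $g$ of degree $r$, in a fixed order. Declare failure if there is no such eigenvalue.

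Each surviving pair $(g,\gamma)$ can be written uniquely as $g=c(\gamma\oplus g')c^{-1}$, where $(\gamma,g')\in\Omega$ and $c$ lies in a fixed transversal of $G_k/(F^\times\times G_{k-r})$. Explicitly, let $P$ be the minimal polynomial of $\gamma$. The matrix $c$ sends $1\in F$ to the first reduced echelon basis vector of $\ker P(g)$, and it intertwines $\gamma$ with $g$ on that kernel. Its last $k-r$ columns are the reduced echelon basis of $\operatorname{im}P(g)$. This change of variables is efficient.

The amplitude does not depend on $c$, so that register factors off. What remains is the complex conjugate of the function

$$k^{-1/2}\,\chi_\sigma(\gamma\oplus g')\,1_\Omega(\gamma,g')$$

in $L^2(F^\times\times G_{k-r})$, taken with the uniform probability measure.

On $\Omega$ the two blocks have no common eigenvalue, so all elements of $(\gamma\oplus g')U_{(r,k-r)}$ are conjugate. The character therefore agrees there with its Harish-Chandra restriction. By (R3) and (R4), it agrees on $\Omega$ with

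$$\Phi(\gamma,g')=(-1)^{r-1}\sum_{\theta\circ\operatorname{Nm}\in\Theta_r(\sigma)}\theta(\operatorname{Nm}\gamma)\,\chi_{\sigma-(r/d_\rho)\rho}(g'),$$

where $\rho$ is the orbit of $\theta$. Each summand has norm one. For each $g'$, the fraction of $\gamma$ excluded from $\Omega$ is at most

$$\frac{k+2q^{r/2}}{q^r-1}\le 6kq^{-r/2}<\frac1{16k^2}.$$

There are at most $k$ summands, so

$$\|\Phi-\Phi1_\Omega\|\le\tfrac14.\tag{3}$$

Now Fourier sample $\gamma$ over $F^\times$ and conjugate the resulting character. By (3), each element of $\Theta_r(\sigma)$ appears with probability at least $9/(16k)$. All other characters together appear with probability at most $1/(16k)$. Repeat, and keep the characters whose frequency exceeds $1/(4k)$. Hoeffding's inequality completes the proof. ∎

**Lemma 4.** *For cuspidal $\rho$, the map $|\rho\rangle\mapsto|\rho\rangle\otimes\hat J_\rho$ is efficient.*

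*Proof.* Put $d=d_\rho$. Only finitely many pairs $(q,d)$ satisfy $q^d<10^4d^6$. They give finitely many fixed vectors with algebraic entries, which (Q1) prepares. So assume $q^d\ge10^4d^6$.

Lemmas 2 and 3 with $r=k=d$, together with (1) and (Q2), show that the line $\mathbb CJ_\rho$ is testable in $f_d\mathbb C[G_d]f_d$.

Let $\mathcal E\subset G_d$ be the set of matrices with irreducible characteristic polynomial. By (R4), the values of $\chi_\rho$ on $\mathcal E$ are computable and have modulus at most $d$. A controlled rotation of the uniform superposition therefore produces, on a flagged branch, the vector

$$a=d^{-1}|G_d|^{-1/2}\sum_{g\in\mathcal E}\overline{\chi_\rho(g)}\,g .$$

Each class in $\mathcal E$ has $d$ eigenvalues and a centralizer of order $q^d-1$. Hence (3) gives

$$\langle\hat z_\rho,a\rangle=d^{-2}\|\Phi1_\Omega\|^2\ge d^{-2}\big(\sqrt d-\tfrac14\big)^2\ge\frac1{2d}.$$

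Since $\beta_\rho=1$, equation (2) gives $W\hat J_\rho=\hat z_\rho$. The projection of $W^*a$ onto $\mathbb CJ_\rho$ is thus a positive multiple of $\hat J_\rho$, of norm at least $1/(2d)$. Apply (Q3). ∎

**Proposition 5.** *The map $\xi\mapsto\sum_\sigma|\sigma\rangle\otimes J_\sigma\xi$ is efficient on $f_kH$.*

*Proof.* By (Q2), it is enough to find $\sigma$ from samples. Lemmas 2 and 3 find the cuspidals in $\sigma$ of each degree $r$ with $q^r\ge10^4k^6$: they are the orbits of size $r$ in $\Theta_r(\sigma)$. There are only $O(k^6)$ cuspidals of the remaining degrees. We therefore have a list of polynomially many candidates, and it remains to find the multiplicity $m_\rho$ of each candidate $\rho$.

We first increase that multiplicity by a known amount. Let $M$ be the least positive integer with $2^M\ge10^4(k+Mk)^6$, so that $2^M=\mathrm{poly}(k)$. Put $d=d_\rho$, $t=q^{-d}$ and $\sigma^+=\sigma+M\rho$. Using Lemmas 2 and 4, prepare the normalization of

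$$J_\sigma\circ J_\rho\circ\cdots\circ J_\rho\qquad(M\text{ copies of }J_\rho).$$

This only requires filling the blocks above the diagonal with uniform superpositions.

This projection generates the module $\tau_\sigma\times\rho^{\times M}$. Its only generic constituent is $\tau_{\sigma^+}$, which occurs once. By (R3), the squared norm of the state in that block is

$$\frac{\dim\tau_{\sigma^+}}{\dim(\tau_\sigma\times\rho^{\times M})}=\prod_{i=1}^M\frac{1-t}{1-t^{m_\rho+i}}\ge2^{-M}.$$

The procedure of Lemma 2 rejects all nongeneric blocks. It therefore produces $\hat z_{\sigma^+}$ with inverse polynomial probability.

For $1\le j\le k/d$, Lemma 3 applies to $\sigma^+$ with $r=(M+j)d$. The characters coming from $\rho$ lie in $\Theta_r(\sigma^+)$ exactly when $j\le m_\rho$. This determines $m_\rho$. ∎

## 5. Two circuits for Hecke algebras

Let $v=q^{-d/2}$, $t=v^2$ and $[r]=(v^r-v^{-r})/(v-v^{-1})$. The Hecke algebra $\mathcal H_m(v)$ has self-adjoint generators $b_i$ satisfying the braid relations and

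$$b_i^2=1+(v-v^{-1})b_i.$$

Its standard basis $b_w$, $w\in S_m$, is orthonormal for the trace $\operatorname{tr}b_w=\delta_{w,1}$.

We use Young's orthogonal form and the hook formula for this trace [6, Ch. 10]. The irreducible module $V^\lambda$ has an orthonormal basis of standard tableaux, with

$$b_i|S\rangle=\frac{v^r}{[r]}|S\rangle+\sqrt{1-[r]^{-2}}\;|s_iS\rangle,\qquad r=c_{i+1}-c_i.\tag{4}$$

Here $c_i$ is the content (column minus row) of the box containing $i$. The corresponding matrix units satisfy

$$\kappa_\lambda:=\operatorname{tr}E_{SS}^\lambda=t^{\sum_i(i-1)\lambda_i}\prod_{\square\in\lambda}\frac{1-t}{1-t^{\operatorname{hook}(\square)}}.$$

The next circuit is a unitary version of Schensted insertion, in Fomin's local form. It is related to Berg's $q$-Schur transform [2] and to the Mackey recursion of [4].

**Lemma 6.** *The unitary $\hat E^\lambda_{SS'}\mapsto|S,S'\rangle$ is efficient, with $\mathcal H_m(v)$ encoded in the basis $b_w$.*

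*Proof.* Write $b_w=b_jb_{j+1}\cdots b_{m-1}b_{w'}$ with $1\le j\le m$ and $w'\in S_{m-1}$. Transform $b_{w'}$ recursively. This gives pairs of tableaux $S,S'$ of a common shape $\nu\vdash m-1$.

Write $S\lambda$ for the extension of $S$ to a shape $\lambda=\nu+\square$. Since $E^\nu_{SS'}=\sum_\lambda E^\lambda_{S\lambda,S'\lambda}$, it remains to apply

$$I^\nu|j,S\rangle=\sum_\lambda\sqrt{\kappa_\lambda/\kappa_\nu}\;b_j\cdots b_{m-1}|S\lambda\rangle$$

and then extend $S'$ to the new shape. The elements $b_j\cdots b_{m-1}\hat E^\nu_{SS'}$ are orthonormal. Hence $I^\nu$ is an isometry, and by dimension it is onto $\bigoplus_{\lambda=\nu+\square}V^\lambda$.

We implement $I^\nu$ in two stages. If $j<m$, remove the last box of $S$, record the resulting shape $\eta$, and apply $I^\eta$. If $j=m$, keep $S$ and replace $j$ by a symbol $*$ in the $\eta$ register. In either case, let $\mu\vdash m-1$ be the shape of the tableau now held. Then apply

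$$|\eta\rangle\mapsto\sum_\lambda\sqrt{\frac{\kappa_\lambda\kappa_\eta}{\kappa_\mu\kappa_\nu}}\,\langle\eta\mu\lambda|b_{m-1}|\eta\nu\lambda\rangle\,|\lambda\rangle,\qquad
|*\rangle\mapsto\sum_\lambda\sqrt{\frac{\kappa_\lambda}{\kappa_\nu}}\,|\lambda\rangle .$$

The matrix element is given by (4) and depends only on the displayed shapes. Substitution shows that the two stages compose to $I^\nu$.

The first stage is unitary onto the span of all admissible pairs of a tableau and a symbol $\eta$ or $*$. So, for fixed $\mu,\nu$, the second stage is an isometry. It has dimension $O(m)$, and (Q1) applies. Each $I^\nu$ makes one controlled recursive call, so there are $O(m^2)$ such steps in all. ∎

**Lemma 7.** *Fix $m=m_1+\cdots+m_\ell$ with $m_i\ge0$. Consider the subspace of $V^\lambda$ on which $b_i=v$ whenever $i$ is not a partial sum. It has a real orthonormal basis $\phi_T$, indexed by chains*

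$$T:\quad\varnothing=\lambda^0\subseteq\cdots\subseteq\lambda^\ell=\lambda$$

*in which $\lambda^i/\lambda^{i-1}$ is a horizontal strip of size $m_i$. The map $|T\rangle\mapsto\phi_T$ is efficient.*

*Proof.* The relevant generators preserve the chain of shapes, so we treat each skew shape separately. By (4), the eigenvalue equations impose two conditions. The coefficient of $S$ vanishes if $i$ and $i+1$ share a column. If $|r|\ge2$, the coefficient of $s_iS$ is $\sqrt{[r-1]/[r+1]}$ times that of $S$.

The standard fillings of a skew shape are connected by these swaps, so the solution space has dimension at most one. If two boxes share a column, some filling has consecutive entries in that column, and the solution space is zero.

In a horizontal strip with $k$ boxes the contents are distinct. They differ by one only for neighbours in a row. A solution is given by the positive square roots of

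$$\frac1{[1][2]\cdots[k]}\prod_{i<j}\frac{[c_j-c_i+1]}{[c_j-c_i]}.\tag{5}$$

To prepare it, fill the boxes from last to first. If $Y$ is the set of unused contents, choose $c\in Y$ with probability

$$\frac1{[\,|Y|\,]}\prod_{c'\in Y\setminus\{c\}}\frac{[c-c'+1]}{[c-c']}.$$

These numbers are nonnegative, and they vanish exactly when $c+1\in Y$. They sum to one by the partial fraction identity

$$\sum_{i=1}^{k}\prod_{j\ne i}\frac{tX_i-X_j}{X_i-X_j}=\frac{1-t^k}{1-t},$$

applied to the numbers $t^c$, $c\in Y$. Their product along a filling is (5). Make these choices coherently using (Q1). Finally erase $T$, which the filling determines. ∎

## 6. Moving into a Hecke algebra

Fix a support $\sigma$ of degree $k$. A *word* is an ordering $\boldsymbol\rho=(\rho_1,\dots,\rho_m)$ of $\sigma$. Put

$$e_{\boldsymbol\rho}=J_{\rho_1}\circ\cdots\circ J_{\rho_m},\qquad
A_\sigma=\bigoplus_{\boldsymbol\rho,\boldsymbol\rho'}e_{\boldsymbol\rho'}\mathbb C[G_k]e_{\boldsymbol\rho}.$$

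The projection $e_{\boldsymbol\rho}$ generates $\rho_1\times\cdots\times\rho_m$. Distinct words give orthogonal projections, because distinct $f_\alpha$ are orthogonal and so are distinct $J_\rho$ of one degree.

For $w\in S_m$, let $\dot w$ be the block permutation matrix that moves block $i$ to position $w(i)$. Write $d_i=d_{\rho_i}$ and define

$$b(w,\boldsymbol\rho)=\Bigg(\prod_{\substack{i<j\\ w(i)>w(j)}}\epsilon_{ij}\,q^{d_id_j/2}\Bigg)\,e_{w\boldsymbol\rho}\,\dot w\,e_{\boldsymbol\rho}.$$

Here $\epsilon_{ij}=-\theta(-1)$ if $\rho_i=\rho_j$ contains $\theta$, and $\epsilon_{ij}=1$ otherwise. Let $w^\rho\in S_{m_\rho}$ be the permutation that $w$ induces on the occurrences of $\rho$.

The algebraic part of the next lemma is the type A case of Howlett–Lehrer theory [10]. We include a proof because the circuit needs the exact normalization.

**Lemma 8.** *The assignment $b(w,\boldsymbol\rho)\mapsto E_{w\boldsymbol\rho,\boldsymbol\rho}\otimes\bigotimes_\rho b_{w^\rho}$ is a $*$-isomorphism*

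$$A_\sigma\cong\operatorname{Mat}_{\mathrm{words}}(\mathbb C)\otimes\bigotimes_\rho\mathcal H_{m_\rho}(q^{-d_\rho/2})$$

*that scales the inner product by a constant. The map $|\boldsymbol\rho,w\rangle\mapsto|w\boldsymbol\rho,\boldsymbol\rho\rangle\otimes\hat b(w,\boldsymbol\rho)$ is efficient.*

*Proof.* Let $\alpha=(d_1,\dots,d_m)$. Let $u_w^-$ be the average over the block lower unitriangular group supported on the inversions of $w$. Then

$$e_{w\boldsymbol\rho}\,\dot w\,e_{\boldsymbol\rho}=\dot w\,u_w^-\,(J_{\rho_1}\otimes\cdots\otimes J_{\rho_m})\,u_\alpha .$$

Block LDU factorization is unique and efficiently computable. This shows that $\|b(w,\boldsymbol\rho)\|=\|e_{\boldsymbol\rho}\|$, which is independent of the word. With Lemma 4, it also prepares $\hat b(w,\boldsymbol\rho)$.

Given the two words, distinct $w$ give distinct parabolic double cosets, which are recognized by ranks of submatrices. So $w$ can be erased. By (R2), the elements $b(w,\boldsymbol\rho)$ form an orthogonal basis of $A_\sigma$.

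We have $b(w,\boldsymbol\rho)^*=b(w^{-1},w\boldsymbol\rho)$. When lengths add, $b(w',w\boldsymbol\rho)b(w,\boldsymbol\rho)=b(w'w,\boldsymbol\rho)$, because each block of the middle unipotent radical is absorbed on the left or on the right. It remains to check the quadratic relations. By associativity of $\circ$, we may take $m=2$.

If $\rho_1\ne\rho_2$, then $e_{\boldsymbol\rho}\mathbb C[G_k]e_{\boldsymbol\rho}$ is a line. Comparing traces gives $b(s_1,\boldsymbol\rho)^*b(s_1,\boldsymbol\rho)=e_{\boldsymbol\rho}$.

If $\rho_1=\rho_2=\rho$ has degree $d$, put $e=e_{\boldsymbol\rho}$ and $B=q^{d^2/2}e\dot s_1e$. Then

$$B^2=\sum_{X\in M_d(\mathbb F_q)}e\begin{pmatrix}1&0\\X&1\end{pmatrix}e .$$

The coefficient of $e$ is $1$, by the norm calculation. Only invertible $X$ contribute to the double coset of $\dot s_1$, and each contributes $e\,\dot s_1\operatorname{diag}(X,-X^{-1})\,e$. By Schur orthogonality, the coefficient of $B$ is

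$$\theta(-1)\,q^{-d^2/2}\,|G_d|/N_d=\theta(-1)(q^{d/2}-q^{-d/2}).$$

Thus $-\theta(-1)B$ satisfies the quadratic relation of $\mathcal H_2(q^{-d/2})$. The stated bijection of bases therefore respects multiplication by generators. ∎

It follows that the irreducibles with support $\sigma$ are indexed by multipartitions $\lambda=(\lambda(\rho))_\rho$ with $|\lambda(\rho)|=m_\rho$. Call them $\pi_\lambda$.

Fix an order on the cuspidals. Let $\boldsymbol\rho(\sigma)$ be the sorted word, and put $p_\sigma=e_{\boldsymbol\rho(\sigma)}z_\sigma$. By (R3), this is a minimal projection.

*Every Hecke generator acts on $p_\sigma$ by its eigenvalue $v$.* By the restriction formula in (R3), it suffices to check this for $\sigma=2\rho$. There the dimension formula gives

$$\frac{\operatorname{tr}p_\sigma}{\operatorname{tr}e_{(\rho,\rho)}}=\frac1{1+t}=\kappa_{(2)}\ne\kappa_{(1,1)}.$$

**Proposition 9.** *There are elements $y_\sigma\in\mathbb C[G_k]$ with $y_\sigma^*y_\sigma=J_\sigma$ and $y_\sigma y_\sigma^*=p_\sigma$ such that, given $\sigma$, the map $\xi\mapsto y_\sigma\xi$ is efficient on $J_\sigma H$.*

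*Proof.* Let $\boldsymbol\rho=\boldsymbol\rho(\sigma)$. Let $\alpha$ be its sequence of degrees and $\alpha'$ the reverse sequence. Let $\dot w$ be the block reversal carrying $L_{\alpha'}$ to $L_\alpha$. Then

$$e_{\boldsymbol\rho}\,\dot w\,f_k=u_\alpha\,(J_{\rho_1}\otimes\cdots\otimes J_{\rho_m})\,\dot w\,u^\psi_{\alpha'},$$

where $u^\psi_{\alpha'}$ is the idempotent of the restriction to $U_{\alpha'}$ of the character defining $f_k$.

Since $\dot wU_{\alpha'}\dot w^{-1}$ is opposite to $U_\alpha$, the factorization in $U_\alpha L_\alpha\dot wU_{\alpha'}$ is unique and efficiently computable. Hence this element is nonzero, and Lemma 4 prepares its normalization.

By (R3), the element lies in the line $p_\sigma\mathbb C[G_k]J_\sigma$. Let $y_\sigma$ be its positive multiple that is a partial isometry. Then $\|y_\sigma\|^2=\dim\tau_\sigma/|G_k|$.

For $\xi\in f_kH$, prepare $\hat y_\sigma$ and a uniform $x\in X_{(k)}$. Multiply $\hat y_\sigma$ by $g_x$ on the right, and invert Lemma 1 on $|x\rangle\otimes\xi$. Then apply $\Delta^*$. Since $\Delta^*(a\otimes\xi)=|G_k|^{-1/2}a\xi$, the result is

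$$\Delta^*\Big(N_k^{-1/2}\sum_x\hat y_\sigma g_x\otimes g_x^{-1}\xi\Big)=\sqrt{N_k/|G_k|}\;\hat y_\sigma\xi=\sqrt{\beta_\sigma}\;y_\sigma\xi .$$

Now use (1) and (Q3). ∎

## 7. The transform over $\mathrm{GL}_n(\mathbb F_q)$

Consider labels $a=(x;\sigma_1,\dots,\sigma_\ell)$, where $x\in X_\alpha$ for a composition $\alpha$ of $n$, and $\deg\sigma_i=\alpha_i$. Put

$$Y_a=(y_{\sigma_1}\circ\cdots\circ y_{\sigma_\ell})\,g_x,\qquad p_a=p_{\sigma_1}\circ\cdots\circ p_{\sigma_\ell}.$$

Lemma 1 and Proposition 9 give

$$\sum_aY_a^*Y_a=1,\qquad Y_aY_{a'}^*=\delta_{aa'}\,p_a.\tag{6}$$

**Step 1.** Apply Lemma 1, and then Propositions 5 and 9 in each diagonal block. Do the same on the right. This implements the unitary

$$\xi\longmapsto\sum_{a,a'}|a,a'\rangle\otimes Y_a\xi Y_{a'}^*$$

from $\mathbb C[G_n]$ onto $\bigoplus_{a,a'}p_a\mathbb C[G_n]p_{a'}$.

**Step 2.** By (R2), a nonzero summand has the same total support $\sigma$ on both sides, so it lies in $A_\sigma$. The labels $a,a'$ determine its two words, by concatenating the words $\boldsymbol\rho(\sigma_i)$. Invert the circuit of Lemma 8, and apply Lemma 6 for each cuspidal in $\sigma$. We now hold a multipartition $\lambda$ and two tuples of standard tableaux of shape $\lambda$.

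**Step 3.** For each cuspidal, $p_a$ imposes exactly the eigenvalue conditions of Lemma 7. Hence $p_a\pi_\lambda$ has a real orthonormal basis $\phi_T$, indexed by chains of multipartitions

$$T:\quad\varnothing=\lambda^0\subset\cdots\subset\lambda^\ell=\lambda .$$

Each difference is a horizontal strip in every component, and $\lambda^i/\lambda^{i-1}$ has support $\sigma_i$. Invert Lemma 7 on both sides. Erase the supports $\sigma_i$, which the chains determine. The output is a superposition of labels $|\lambda,(x,T),(x',T')\rangle$.

All three steps are efficient. To identify their product, regard $\phi_T\phi_{T'}^*$ as an element of the $\lambda$-block of $A_\sigma$, and define

$$E^\lambda_{(x,T),(x',T')}=Y_a^*\,(\phi_T\phi_{T'}^*)\,Y_{a'} .$$

By (6), these elements form a complete system of matrix units in $\mathbb C[G_n]$. Step 1 sends this element to $|a,a'\rangle\otimes\phi_T\phi_{T'}^*$. Steps 2 and 3 send its normalization to $|\lambda,(x,T),(x',T')\rangle$, with coefficient $1$. The circuit is therefore the QFT over $\mathrm{GL}_n(\mathbb F_q)$. ∎

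*Remark.* For a unipotent representation, counting the labels $(x,T)$ gives $\sum_Pq^{\operatorname{maj}(P)}$, summed over standard tableaux $P$ of the transposed shape. This is the dimension formula used in [9].

## 8. The other linear groups

### The special linear group

For a character $\omega$ of $\mathbb F_q^\times$, put $D_\omega g=\overline{\omega(\det g)}\,g$. The maps $D_\omega$ are efficient $*$-automorphisms of $\mathbb C[G_n]$, and their common fixed algebra is $\mathbb C[\mathrm{SL}_n(\mathbb F_q)]$.

Let $\omega$ act on cuspidals by $\theta\mapsto\theta\cdot(\omega\circ\operatorname{Nm})$, and hence on multipartitions and chains. The map $D_\omega$ sends $J_\sigma$ to $J_{\omega\sigma}$. It sends $b(s_i,\boldsymbol\rho)$ to $\pm b(s_i,\omega\boldsymbol\rho)$, and the quadratic relation forces the sign $+$ when $\rho_i=\rho_{i+1}$. Therefore it sends $z_{\pi_\lambda}$ to $z_{\pi_{\omega\lambda}}$.

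Embed each $z_{\pi_{\lambda^i}}$ in the upper left corner. It commutes with $y_{\sigma_1}\circ\cdots\circ y_{\sigma_\ell}$, and on $p_a\pi_\lambda$ it selects the chains passing through $\lambda^i$. Hence

$$E^\lambda_{(x,T),(x,T)}=g_x^{-1}\,(J_{\sigma_1}\circ\cdots\circ J_{\sigma_\ell})\Big(\prod_iz_{\pi_{\lambda^i}}\Big)\,g_x .$$

So $D_\omega$ permutes the diagonal matrix units, sending the index $i=(x,T)$ to $\omega i=(x,\omega T)$.

Let $o_\lambda$ be the index whose chain adds the $j$th rows of all components at step $j$, and whose nonzero vectors $x_j$ all equal $(0,\dots,0,1)$. Then $\omega o_\lambda=o_{\omega\lambda}$. Define phases $c(\omega,i)$ and operators $R_\omega$ by

$$D_\omega E^\lambda_{i,o_\lambda}=c(\omega,i)\,E^{\omega\lambda}_{\omega i,o_{\omega\lambda}},\qquad R_\omega|i\rangle=c(\omega,i)|\omega i\rangle .$$

Then $\omega\mapsto R_\omega$ is a unitary representation, and it is efficient by §7. Since $E_{ij}=E_{io}E_{jo}^*$, the map $D_\omega$ acts in the Fourier basis as $R_\omega\otimes\overline{R_\omega}$.

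We can compute a canonical member $\lambda_0$ of the orbit of $\lambda$. Write the characters of $\mathbb F_{q^d}^\times$ as exponents modulo $q^d-1$. At most $n$ characters $\theta$ occur in the support of $\lambda$. For each of them, exactly one twist $\omega$ makes its exponent less than $(q^d-1)/(q-1)$. The resulting set of translates $\omega\lambda$ depends only on the orbit, and we take its least member. The stabilizer of $\lambda$ acts freely on these characters. It is therefore cyclic of order $h\le n$, and a canonical generator $\omega_0$ is found by trial.

Now apply the transform of §7 to $\xi\in\mathbb C[\mathrm{SL}_n(\mathbb F_q)]$. Compute the twist $\omega$ of least exponent with $\lambda=\omega\lambda_0$, and apply $R_\omega^{-1}\otimes\overline{R_\omega}^{-1}$. Since $\xi$ is fixed by all twists, the $\omega$ register is now uniform on the exponents $0,\dots,(q-1)/h-1$. Unprepare it, controlled on $\lambda_0$.

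The map $\xi\mapsto(\pi_{\lambda_0}(\xi))_{\lambda_0}$ identifies the fixed algebra with the direct sum of the commutants of the operators $R=R_{\omega_0}$. So the eigenspaces of these operators are the irreducible representations of $\mathrm{SL}_n(\mathbb F_q)$, each occurring once. It remains to diagonalize $R$.

Take an orbit of $\omega_0$ on indices, with size $h'\le h$ and least element $i_0$. Its span has the orthonormal basis $R^s|i_0\rangle$, $0\le s<h'$. Computing $s$ and applying $R^{-s}$ converts this basis to $|s,i_0\rangle$. We have $R^{h'}|i_0\rangle=\zeta|i_0\rangle$ for an $h$th root of unity $\zeta$, which phase estimation finds. A Fourier matrix of size $h'$, twisted according to $\zeta$, then passes to an eigenbasis labelled by $i_0$ and the eigenvalue. Erase $\zeta$, which is the $h'$th power of that eigenvalue.

Apply this circuit to the row index and its complex conjugate to the column index. The two eigenvalue labels agree, so erase one. The resulting isometry sends each matrix unit of $\mathbb C[\mathrm{SL}_n(\mathbb F_q)]$, taken in these eigenbases, to a positive multiple of its label. It is therefore the QFT.

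### The projective groups

Let $G$ be $\mathrm{GL}_n(\mathbb F_q)$ or $\mathrm{SL}_n(\mathbb F_q)$, and let $Z$ be its cyclic subgroup of scalar matrices. Cosets of $Z$ have efficiently computable canonical representatives, so the map

$$|gZ\rangle\longmapsto|Z|^{-1/2}\sum_{z\in Z}|gz\rangle$$

is efficient. Following it by the QFT over $G$ gives exactly the QFT over $G/Z$. This completes the proof of the theorem. ∎
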